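\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem*{thmA}{Theorem~1}
\newtheorem*{thmB}{Theorem~2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fr}{\mathfrak}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ssm}{\smallsetminus}

\begin{document}

\title{The critical zoom of a flag variety}
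\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine how the rational points of bounded height are
  distributed near a rational point of an arbitrary flag variety $G/P$
  over $\Q$. For every ample height we show that the critical zoom
  factor is the least degree of a very free rational curve, and that
  the critical zoom has a limit measure, which we compute. For the
  anticanonical height we also prove equidistribution at every weaker
  zoom. This solves the local distribution problem of Pagelot and
  Huang at the rational points of flag varieties.
\end{abstract}

\maketitle

\section{Introduction}

Consider a flag variety $X=G/P$ of dimension $n>0$, where $G$ is a
semisimple group over $\Q$, not necessarily split, and fix a point
$x\in X(\Q)$. Let $H$ be the height attached to an ample line bundle
$L$ with an adelic metric. Identify a neighborhood of $x$ with the
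tangent space $V=T_xX$, and let $z_t(y)\in V$ be the point $y$ magnified
by the factor $1/t$. Given $r>0$ and a dense open subset
$\Omega\subset X$, the \emph{zoom measures} on $V(\R)$ are defined by
\[
  \delta_{r,t}(F)=\sum_{y\in\Omega(\Q),\ H(y)\le t^{-r}}F(z_t(y)),
  \qquad F\in C_c(V(\R)).
\]
The local distribution problem asks for their behavior as $t\to0$. The
set $\Omega$ serves to remove subvarieties on which points accumulate
near $x$. If $r$ is small, then no points remain visible, while for
large $r$ one expects a uniform distribution. The threshold at which
points first appear is called the \emph{critical zoom}. It is the
generic version of the approximation constant studied by McKinnon and
Roth \cite{MR}.

This problem was introduced by Pagelot \cite{Pa}, who found limit
measures for projective spaces and some toric surfaces. Huang treated
further toric surfaces, raised the question in higher dimension, and
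proposed a local form of the Batyrev--Manin--Peyre principle
\cite{H1,H2,H3}; see also Peyre's survey \cite{Pe2}. For flag varieties
the global distribution is known from \cite{FMT,Pe1}. The closest local
results are due to Huang and de Saxc\'e \cite{HS}. They prove
equidistribution around generic real points in $\Q$-rank one. In higher
rank they obtain it for sufficiently weak zooms and ask for the optimal
range. Quadrics have also been studied with the circle method
\cite{HSS}. In this paper we compute the critical zoom at a rational
point for all flag varieties and all ample heights.

We take $\Omega$ to be the open orbit of a minimal parabolic
$\Q$-subgroup that fixes $x$. It can be identified with a unipotent
group $N$, and its complement is the zero set of a section $p$ of $L$.
Let $p_0$ be the leading term of $p$ at $x$. The product $q(y)$ of the
local heights $\|p(y)\|_\ell^{-1}$ over all primes $\ell$ will be called
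the \emph{denominator} of $y\in\Omega(\Q)$. There is a very free
rational curve $C\subset X_\C$ whose degree is minimal for all ample
line bundles at once. Set
\[
  \alpha=L\cdot C \qquad\text{and}\qquad m=-K_X\cdot C-n .
\]
The curve $C$ determines a $\Q$-subgroup $J\subset N$. To each rational
coset $w$ of $J$ we attach a cone $\cO_w\subset V(\R)$ of the same
dimension as $J$, consisting of directions in which $w$ approaches $x$,
together with a positive smooth measure $\nu_w$ on this cone. Let
$\theta_w(Q)$ be the number of rational points of denominator at most
$Q$ per unit volume of $w$. All convergence of measures is tested on
continuous functions with compact support.

\begin{thmA}
  If $r<\alpha$, then $\delta_{r,t}$ vanishes on any given compact set
  for small $t$. If $r=\alpha$, then $t^m\delta_{\alpha,t}$ converges as
  $t\to0$ to the non-zero Radon measure
  \[
    \mu=\sum_{w\in(N/J)(\Q)}\theta_w(|p_0|)\,\nu_w .
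  \]
\end{thmA}

The limit is absolutely continuous when $J=N$, and is otherwise carried
by countably many cones of smaller dimension. Both cases occur in
every rank. For example, the limit is absolutely continuous for spheres
and for $\Gr(k,2k)$, whereas for the variety of complete flags in $\Q^d$
it lives on linear spaces of dimension $\lfloor d/2\rfloor$. Our proof
also shows that $\alpha$ is the essential approximation constant of
$x$. In particular, this constant does not depend on the $\Q$-form of
$X$.

Now let $L=-K_X$, and let $\rho$ be the Picard rank of $X$ over $\Q$. By
Franke, Manin, and Tschinkel \cite{FMT} and Peyre \cite[\S6.2]{Pe1} (see
also \cite[\S3.2]{Pe2}), every continuous function $\phi$ on $X(\R)$
satisfies
\begin{equation}\label{eqn:global}
  \lim_{Y\to\infty}\frac1{Y(\log Y)^{\rho-1}}\sum_{H(y)\le Y}\phi(y)
  =\int\phi\,d\omega ,
\end{equation}
where $\omega$ is a positive multiple of the measure defined by the real
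metric on $-K_X$. The density of $\omega$ at $x$ is a Lebesgue measure
$\omega_x$ on $V(\R)$.

\begin{thmB}
  Let $L=-K_X$ and $r>\alpha$, and write $Y=t^{-r}$. As $t\to0$ we have
  \[
    \frac{\delta_{r,t}}{t^n\,Y(\log Y)^{\rho-1}}\ \longrightarrow\
    \Bigl(1-\frac\alpha r\Bigr)^{\rho-1}\omega_x .
  \]
\end{thmB}

For the anticanonical height, the two theorems cover all values of $r$
and give the exact range of equidistribution around a rational point.
When $\rho>1$, the constant is strictly smaller than the one suggested
by (\ref{eqn:global}). We make no claim about irrational centers, or
about $r>\alpha$ for other line bundles.

The proofs use only symmetries that fix $x$. Points of bounded
denominator form finitely many orbits of a lattice in $N$, and we count
them by smoothing, in the manner of \cite{DRS,EM}. When a point tends to
$x$ in a general direction, its stabilizer degenerates to the stabilizer
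of a tangent vector. As in \cite{EMS}, this degeneration makes limit
measures invariant under a unipotent group. The curve $C$ shows that
the group is large enough for the classical theory of nilflows to
determine these measures.

Section~\ref{sec:cell} contains notation and the basic properties of
denominators. The curve $C$, the group $J$, and the measures $\nu_w$ are
constructed in Section~\ref{sec:curves}, and the counting result is
proved in Section~\ref{sec:equi}. We deduce Theorems 1 and 2 in
Section~\ref{sec:zoom} and work out several families in
Section~\ref{sec:examples}.

\section{The big cell}\label{sec:cell}

We may assume that $G$ is simply connected and that $P$ is the
stabilizer of $x$. Every line bundle on $X$ is then $G$-linearized. Lie
algebras are denoted by the corresponding Gothic letters. Choose a
minimal parabolic $\Q$-subgroup $B\subset P$ and an opposite
$\Q$-subgroup $B^\op$. The group $B^\op$ fixes a unique point
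$y_0\in X$, which is therefore rational. Let $P'$ be its stabilizer, set
$M=B\cap P'$, and let $N$ be the unipotent radical of the parabolic
subgroup that contains $B$ and is opposite to $P'$. Then $M$ is
connected, $B=N\rtimes M$, and $N$ acts simply transitively on the open
set $\Omega=B.y_0$. We identify $u\in N$ with $u.y_0\in\Omega$. Thus $N$
acts on $\Omega$ by left translation and $M$ acts by conjugation.

Identify $V=\fr g/\fr p$ with the nilradical of the parabolic subalgebra
that contains $\fr b^\op$ and is opposite to $\fr p$. Our chart at $x$
is $z\mapsto[z]=\exp(z).x$, so that $z_t([z])=z/t$. We set $F(z_t(y))=0$
when $y$ is outside the chart. Since $B$ fixes $x$, the magnified action
\begin{equation}\label{eqn:action}
  b*_tz=z_t(b.[tz])
\end{equation}
extends analytically across $t=0$, where it becomes the linear action
$bz$ of $B$ on $V$.

Up to a scalar, $L$ has a unique non-zero $N$-invariant section $p$,
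which we take to be defined over $\Q$. It is an eigenvector for $B$, and
its zero set is $X\ssm\Omega$ because $L$ is ample. Trivialize $L$ on
the chart by applying $\exp(z)$ to a real vector of norm one in $L_x$.
Then $p$ becomes a polynomial $p(z)$, and $p_0$ denotes its non-zero
homogeneous part of lowest degree. The same construction for $-K_X$
gives polynomials $\Delta$ and $\Delta_0$; if $L=-K_X$ we take
$\Delta=p$. Each of $p$ and $\Delta$ divides a power of the other, so
$p_0$ and $\Delta_0$ have the same zeros. Fix a Lebesgue measure $dz$ on
$V(\R)$. Since $\Delta$ is an $N$-invariant section of $-K_X$, the
formula
\begin{equation}\label{eqn:haar}
  du=dz/|\Delta(z)|
\end{equation}
defines a Haar measure on $N(\R)$.

As in \cite{Pe2}, an adelic metric consists of continuous metrics at all
places, such that the $\ell$-adic metric takes values in
$\ell^\Z\cup\{0\}$ and is given by a fixed model for almost all $\ell$.
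For $u\in N(\Q)$ we have
\begin{equation}\label{eqn:height}
  H(u)=\frac{q(u)}{\|p(u)\|_\infty},\qquad\text{where}\quad
  q(u)=\prod_\ell\|p(u)\|_\ell^{-1}.
\end{equation}
Set $S(Q)=\{u\in N(\Q)\mid q(u)\le Q\}$. Recall that an arithmetic
subgroup of a unipotent $\Q$-group is a cocompact lattice in its group
of real points.

\begin{lemma}\label{lem:denom}
  {\rm(a)} There is an arithmetic subgroup $\Gamma\subset N(\Q)$ such
  that $q(\gamma u)=q(u)$ for all $\gamma\in\Gamma$ and $u\in N(\Q)$.

  \noindent{\rm(b)} The values of any $h\in\Q[N]$ on $S(Q)$ have a
  common denominator.

  \noindent{\rm(c)} The set $S(Q)$ is the union of a finite number
  $\kappa(Q)$ of cosets $\Gamma u$, and it is empty for sufficiently
  small $Q>0$.
\end{lemma}
\begin{proof}
  The factor by which an element of $N(\Q_\ell)$ changes the $\ell$-adic
  metric is a locally constant function on $N(\Q_\ell)\times
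  X(\Q_\ell)$. By compactness of $X(\Q_\ell)$, the metric is preserved
  by a compact open subgroup, which can be taken to be $N(\Z_\ell)$ for
  almost all $\ell$. The rational points in the product of these
  subgroups form the required group $\Gamma$.

  Extend $p$ to a basis $\{s_i\}$ of $H^0(X,L)$. Since $L$ is very
  ample, the functions $s_i/p$ generate $\Q[N]$. The norms
  $\|s_i\|_\ell$ are bounded, and are at most one for almost all $\ell$.
  The least common denominator $\prod_\ell\max_i|(s_i/p)(u)|_\ell$ is
  therefore at most a constant times $q(u)$. This proves (b) and bounds
  $q$ from below. It also shows that $S(Q)$ is closed and discrete in
  $N(\R)$, so (c) follows because $\Gamma$ is cocompact.
\end{proof}

\section{Curves of minimal degree}\label{sec:curves}

\subsection{The cascade}

Over $\overline\Q\subset\C$, choose a maximal torus $T\subset B\cap
B^\op$ and a Borel subgroup $B_0$ with $T\subset B_0\subset B$. Then
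$y_0=w_0.x$, where $w_0$ is the longest element of the Weyl group.
Kostant's \emph{cascade} is the set of positive roots obtained by taking
the highest root of each irreducible component, passing to the roots
orthogonal to these, and repeating. We need three facts from
\cite[Thm.~1.8, Prop.~1.10, Thm.~2.8]{Ko}. The roots of the cascade are
strongly orthogonal, the product of their reflections is $w_0$, and a
sum of non-zero root vectors for their negatives has an open $B_0$-orbit
in $\fr g/\fr b_0$.

Let $\beta_1,\dots,\beta_s$ be the roots in the cascade that are not
roots of the Levi subgroup of $P$, and choose corresponding
$\fr{sl}_2$-triples $(e_i,h_i,f_i)$. We have $f_i\in V$, and
$e_i\in\fr n$ because $w_0\beta_i=-\beta_i$. Set $e=\sum e_i$ and
$f=\sum f_i$. Since $V$ is a quotient of $\fr g/\fr b_0$, the orbit
$\cO=Bf$ is open in $V$. It is defined over $\Q$, being the only open
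orbit.

Let $C$ be the closure of the line $\{[tf]\mid t\in\C\}$. The subgroups
$\SL_2$ of the roots $\beta_i$ commute, and in each of them
$\exp(-e_i/t)\exp(tf_i)$ lies in $s_{\beta_i}B_0$. The remaining
reflections of the cascade fix $x$, so we obtain
\begin{equation}\label{eqn:curve}
  [tf]=\exp(e/t).y_0 \qquad\text{for } t\ne0 .
\end{equation}
In particular, $C$ joins $x$ to $y_0$ and $C\ssm\{x\}\subset\Omega$. It
is the diagonal in a product of $s$ projective lines, so if $L$
corresponds to the dominant weight $\lambda$, then
\begin{equation}\label{eqn:alpha}
  \alpha=L\cdot C=\sum_{i=1}^s\langle\lambda,\beta_i^\vee\rangle .
\end{equation}
The relation between the cascade and minimal degrees appears in
\cite{Ba}, and leading terms of matrix coefficients such as $p$ are
studied in \cite{Ko2}. We include a short proof of what we need.

\begin{lemma}\label{lem:order}
  The polynomial $p_0$ has degree $\alpha$ and has no zeros in $\cO$.
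  The curve $C$ is very free, and every very free rational curve in
  $X_\C$ has $L$-degree at least $\alpha$.
\end{lemma}
\begin{proof}
  For $b\in B(\C)$, the only zero of $p$ on $b.C$ is $x$, so this zero
  has order $\alpha$. The curve $b.C$ is smooth at $x$ with tangent
  vector $bf$. Since $\cO$ is dense, we have $p_0(bf)\ne0$ for some $b$.
  Hence $\deg p_0=\alpha$, which in turn gives $p_0(bf)\neq0$ for all
  $b$. The vector fields in $\fr b$ vanish at $x$ and span $T_X$ over
  $\Omega$, so $T_X|_C$ is ample. Finally, any very free curve can be
  deformed and translated to pass through $x$ and a point of $\Omega$.
  The section $p$ then restricts to a non-zero section with a zero of
  order at least $\alpha$.
\end{proof}

The lemma also applies to $-K_X$, so $\Delta_0$ has degree $m+n$.
Uniformly for $z$ in a compact subset of $V(\R)$, we therefore have
\begin{equation}\label{eqn:leading}
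  t^{-\alpha}\|p([tz])\|_\infty\to|p_0(z)| \qquad\text{and}\qquad
  t^{-m-n}\Delta(tz)\to\Delta_0(z).
\end{equation}

\subsection{The limit fibration}

\begin{defn}
  Let $J\subset N$ be the subgroup whose Lie algebra $\fr j$ is
  generated by $\Ad(M)e$.
\end{defn}

The group $J$ is normalized by $M$. All choices of $(T,B_0)$ are
conjugate under $B\cap B^\op\subset M$. For a given choice, all choices
of $e$ are conjugate under $T$, since the roots $\beta_i$ are linearly
independent. It follows that $\Ad(M)e$ is stable under the Galois group,
so $J$ is defined over $\Q$.

Let $\pi:\Omega=B/M\to B/JM=N/J$ be the projection, and set
$\pi_t(z)=\pi([tz])$. The next result says that this fibration survives
the zoom.

\begin{prop}\label{prop:fibration}
  The map $(z,t)\mapsto\pi_t(z)$ extends holomorphically to a
  neighborhood of $\cO(\C)\times\{0\}$, and $\pi_0(bf)=bJM$ for all
  $b\in B(\C)$. In particular, the stabilizer of $f$ in $B$ is contained
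  in $JM$.
\end{prop}
\begin{proof}
  Fix $b_0\in B(\C)$. Since $\cO$ is open, the map $(b,t)\mapsto(b*_tf,t)$
  is a submersion at $(b_0,0)$. We can therefore find a holomorphic map
  $b(z,t)$ near $(b_0f,0)$ such that $b(b_0f,0)=b_0$ and
  $b(z,t)*_tf=z$. For $t\neq0$, equation (\ref{eqn:curve}) gives
  $[tz]=b(z,t)\exp(e/t).y_0$. As $\exp(e/t)\in J$, we obtain
  $\pi_t(z)=b(z,t)JM$. The right hand side is holomorphic at $t=0$, and
  these local extensions agree by continuity.
\end{proof}

By continuity $\pi_0$ maps real points to real points, and by
equivariance it gives a surjective submersion $\cO(\R)\to N(\R)/J(\R)$.
Let $\cO_w$ be its fiber over $w$. This is a manifold of dimension
$\dim J$, and it is a cone because $\pi_t(az)=\pi_{at}(z)$.

Fix a Haar measure $dj$ on $J(\R)$, and transport it to every coset $w$
by left translation. Let $dw$ be the invariant measure on $N(\R)/J(\R)$
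for which $du=dj\,dw$. We define $\nu_w$ to be the smooth measure on
$\cO_w$ obtained by dividing the density $dz/|\Delta_0|$ by $dw$. Thus
\[
  \nu:=\frac{dz}{|\Delta_0(z)|}=\int\nu_w\,dw \qquad\text{on }\cO(\R).
\]
Since $\nu$ and $dw$ are $N(\R)$-invariant, we have $u_*\nu_w=\nu_{uw}$
for $u\in N(\R)$.

\begin{cor}\label{cor:volume}
  For $F\in C_c(\cO(\R))$ and $w\in N(\R)/J(\R)$ we have
  \[
    t^m\int_{N(\R)}F(z_t(u))\,du\to\int F\,d\nu \qquad\text{and}\qquad
    t^m\int_wF(z_t(j))\,dj\to\int F\,d\nu_w .
  \]
\end{cor}
\begin{proof}
  By (\ref{eqn:haar}), the image of $t^m du$ under $z_t$ is
  $dz/|t^{-m-n}\Delta(tz)|$. Near $\supp F$ this density is smooth in
  $(z,t)$ up to $t=0$, where it equals $\nu$. The second integral is the
  integral of $F$ times this density along the fiber $\pi_t^{-1}(w)$. It
  is continuous at $t=0$ because $\pi_t$ is a smooth family of
  submersions.
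\end{proof}

\section{Equidistribution}\label{sec:equi}

We next show that the integrals in Corollary~\ref{cor:volume} can be
replaced by sums over lattice points. In this section $J$, $N$, and
$\cO$ denote sets of real points, and $M^\circ$ is the identity
component of $M(\R)$, with left Haar measure $dg$.

Let $\Lambda'$ be a lattice in a connected, simply connected nilpotent
Lie group $N'$. A \emph{horizontal character} is a continuous
homomorphism $\chi:N'\to\R$ with $\chi(\Lambda')\subset\Z$. There are
countably many of them. We use the following classical result.

\begin{thm}[\cite{AGH,Par}]\label{thm:nilflow}
  If no non-zero horizontal character vanishes on a given one-parameter
  subgroup of $N'$, then the Haar measure is the only probability
  measure on $N'/\Lambda'$ that this subgroup preserves.
\end{thm}

We treat two cases together. Let $(N_1,\nu_1)$ be either $(J,\nu_J)$ or
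$(N,\nu)$, where $\nu_J$ is the measure attached to the trivial coset.
Let $N_2$ be the smallest normal subgroup of $N_1$ containing $J$. It is
defined over $\Q$ and normalized by $M$, and its complexified Lie
algebra is generated by the conjugates of $e$ under the connected
algebraic group $B_1=N_1M$.

Fix an arithmetic lattice $\Lambda\subset N_1$, and let $t$ run through
a sequence tending to zero. For each $t$, let $S_t\subset N_1$ be a
union of $k_t$ cosets $\Lambda u$, where $1\le k_t<\infty$. Let
$\sigma_t$ be the uniform probability measure on the finite set
$S_t^{-1}/\Lambda\subset N_1/\Lambda$. We assume that
\begin{equation}\label{eqn:hyp}
  \text{the image of $\sigma_t$ in $N_1/N_2\Lambda$ tends to the Haar
  probability measure.}
\end{equation}
This is automatic if $N_1=J$.

Identify $N_1M^\circ/\Lambda$ with $M^\circ\times N_1/\Lambda$ by
$(g,u\Lambda)\mapsto gu\Lambda$. An element $v\in N_1$ then acts by
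$v(g,y)=(g,g^{-1}vg\,y)$, and the measure $\eta_t=dg\otimes\sigma_t$ is
$M^\circ$-invariant. Let $\sigma$ be the Haar probability measure on
$N_1/\Lambda$.

\begin{lemma}\label{lem:translates}
  If $v_t\in N_1$ and $z_t(v_t)$ converges to a point $\xi\in\cO$, then
  $v_t\eta_t\to dg\otimes\sigma$.
\end{lemma}
\begin{proof}
  The projection to $M^\circ$ is proper and sends each $v_t\eta_t$ to
  $dg$. It therefore suffices to identify the limit $\eta$ of a
  convergent subsequence.

  The measure $v_t\eta_t$ is invariant under $v_tM^\circ v_t^{-1}$. The
  Lie algebra of this group is the stabilizer of $v_t.y_0$ in $\fr b$,
  that is, the kernel of the differential at $1$ of
  $b\mapsto b*_tz_t(v_t)$. These differentials converge to the map
  $\fr b\to V$ given by $Z\mapsto Z\xi$, which is surjective. Their
  kernels therefore converge to the stabilizer $\fr b_\xi$. It follows
  that $\eta$ is invariant under $A=\exp(\fr a)$, where
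  $\fr a=\fr n\cap\fr b_\xi$.

  By Proposition~\ref{prop:fibration} we have $v_tJ\to\pi_0(\xi)$. Thus
  $\pi_0(\xi)\in N_1/J$, and we can write $\xi=b_0f$ with
  $b_0\in B_1(\C)$. Since $[e,f]=\sum h_i\in\fr p_\C$, the element $e$
  annihilates $f\in V_\C$. The stabilizer of $f$ in $\fr n_\C$ thus
  contains $e$, and it is contained in $\fr j_\C$ by the same
  proposition. Conjugating by $b_0$ gives
  \begin{equation}\label{eqn:large}
    \Ad(b_0)e\in\fr a_\C\subset(\fr n_2)_\C .
  \end{equation}

  The images of $v_t$ in $N_1/N_2$ converge, so (\ref{eqn:hyp}) implies
  that $\eta$ and $dg\otimes\sigma$ have the same image in
  $N_1M^\circ/N_2\Lambda$. Disintegrate $\eta$ over this space. The
  group $A\subset N_2$ preserves each fiber, hence it preserves almost
  every conditional measure. The fiber over the class of $b$ can be
  identified with $N_2/(N_2\cap\Lambda)$, with $A$ acting through
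  $b^{-1}Ab$.

  Let $\chi$ be a non-zero horizontal character of this nilmanifold. By
  (\ref{eqn:large}), the $B_1(\C)$-conjugates of $\fr a_\C$ generate
  $(\fr n_2)_\C$. The condition $d\chi(\Ad(b^{-1})\fr a)=0$ therefore
  defines a proper Zariski closed subset of $B_1$, which meets
  $N_1M^\circ$ in a null set. For $b$ outside the union of these
  countably many sets, $\Ad(b^{-1})\fr a$ contains a vector on which no
  $d\chi$ vanishes. Theorem~\ref{thm:nilflow} now shows that almost
  every conditional measure is the Haar measure, so
  $\eta=dg\otimes\sigma$.
\end{proof}

\begin{prop}\label{prop:count}
  Assume {\rm(\ref{eqn:hyp})}. For every $F\in C_c(\cO)$ we have
  \[
    \frac{t^m}{k_t}\sum_{u\in S_t}F(z_t(u))\ \longrightarrow\
    \frac1{\vol(N_1/\Lambda)}\int F\,d\nu_1 .
  \]
\end{prop}
\begin{proof}
  Choose non-negative functions $\phi\in C_c(N_1)$ and
  $\psi\in C_c(M^\circ)$ of integral one, and define the smoothed sum
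  \[
    I_t(F)=\frac{t^m}{k_t}\sum_{u\in S_t}\iint
    \psi(g)\phi(a)\,F\bigl(z_t(gaug^{-1})\bigr)\,da\,dg .
  \]
  Set $\Phi(a\Lambda)=\sum_{\gamma\in\Lambda}\phi(a\gamma)$ and
  $c(g)=|\det\Ad(g)|_{\fr n_1}|^{-1}$. The substitution $v=gaug^{-1}$
  gives
  \[
    I_t(F)=t^m\int_{N_1}F(z_t(v))\,D_t(v)\,dv,
  \]
  where
  \[
    D_t(v)=\iint\psi(g)c(g)\,\Phi(g^{-1}vg\,y)\,d\sigma_t(y)\,dg .
  \]
  This is the integral of $\psi c\otimes\Phi$ against $v\eta_t$. Since
  $\supp F$ is a compact subset of $\cO$, Lemma~\ref{lem:translates}
  implies that $D_t(v)$ tends to $\int\psi c\,dg/\vol(N_1/\Lambda)$
  uniformly for $z_t(v)\in\supp F$. Corollary~\ref{cor:volume} then
  gives
  \begin{equation}\label{eqn:smoothed}
    I_t(F)\to\frac{\int\psi c\,dg}{\vol(N_1/\Lambda)}\int F\,d\nu_1 .
  \end{equation}

  To remove the smoothing, choose a non-negative $F_1\in C_c(\cO)$ that
  equals one on a neighborhood of $\supp F$, and let $\epsilon>0$.
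  Suppose that $\phi$ and $\psi$ are supported close enough to the
  identity. By continuity of (\ref{eqn:action}), for small $t$ we have
  \[
    |F(z_t(y))-F(z_t(ga.y))|\le\epsilon\,F_1(z_t(ga.y))
  \]
  for all $y\in X(\R)$, $a\in\supp\phi$, and $g\in\supp\psi$. The sum in
  the proposition therefore lies between $I_t(F-\epsilon F_1)$ and
  $I_t(F+\epsilon F_1)$. We may also assume that
  $|\int\psi c\,dg-1|<\epsilon$. Now apply (\ref{eqn:smoothed}) and let
  $\epsilon\to0$.
\end{proof}

\begin{cor}\label{cor:coset}
  Let $\Lambda\subset J$ be an arithmetic lattice, $u\in N$, and
  $F\in C_c(\cO)$. Then
  \[
    t^m\sum_{v\in u\Lambda}F(z_t(v))\ \longrightarrow\
    \frac1{\vol(J/\Lambda)}\int F\,d\nu_{uJ}.
  \]
\end{cor}
\begin{proof}
  The case $u=1$ is Proposition~\ref{prop:count} with $N_1=J$ and
  $S_t=\Lambda$. The general case follows because the functions
  $z\mapsto F(u*_tz)$ converge uniformly to $z\mapsto F(uz)$, with
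  supports in a fixed compact subset of $\cO$.
\end{proof}

\section{Zoom measures}\label{sec:zoom}

\subsection{Special directions}

Set $\mu_t=t^m\delta_{\alpha,t}$ in the setting of Theorem~1, and
$\mu_t=t^{r-n}|\log t|^{1-\rho}\delta_{r,t}$ in the setting of
Theorem~2. We first show that directions outside $\cO$ can be ignored.
In the second setting this requires a version of (\ref{eqn:global}) for
denominators. On $\Omega(\R)$ we have $\omega=c_0\|p\|_\infty\,du$ for a
constant $c_0>0$, and then $\omega_x=c_0\,dz$.

\begin{lemma}\label{lem:global}
  Let $L=-K_X$. As $Q\to\infty$ we have
  \[
    \kappa(Q)\sim c_0\vol(N(\R)/\Gamma)\,Q(\log Q)^{\rho-1},
  \]
  and the sets $S(Q)^{-1}/\Gamma$ become equidistributed in
  $N(\R)/\Gamma$.
\end{lemma}
\begin{proof}
  The condition $q(u)\le Q$ means that $H(u)\le Q/\|p(u)\|_\infty$.
  Given a non-negative $\phi\in C_c(N(\R))$, split it into pieces on
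  whose supports $\|p\|_\infty$ is almost constant, and apply
  (\ref{eqn:global}) to bound each piece from above and below. This
  gives
  \[
    \frac1{Q(\log Q)^{\rho-1}}\sum_{u\in S(Q)}\phi(u)\to c_0\int\phi\,du .
  \]
  Both claims follow, since inversion preserves $du$ and every
  continuous function on $N(\R)/\Gamma$ is the sum of the
  $\Gamma$-translates of a function in $C_c(N(\R))$.
\end{proof}

\begin{lemma}\label{lem:tail}
  Assume that $\mu_t$ converges on $\cO(\R)$ to a measure $\mu'$. Then
  the extension of $\mu'$ by zero is a Radon measure on $V(\R)$, and
  $\mu_t$ converges to it on $V(\R)$.
\end{lemma}
\begin{proof}
  Choose a compact neighborhood $\cW$ of $1$ in $N(\R)$ whose translates
  $\cW\gamma$ for $\gamma\in\Gamma$ are disjoint. Let $K\subset V(\R)$
  be compact, and let $K'$ be a compact neighborhood of $\cW K$. Suppose
  that $u$ is counted by $\delta_{r,t}(K)$ and that $v\in\cW u$. For
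  small $t$, the point $z=z_t(v)$ lies in $K'$. Since $p$ is
  $N$-invariant and $\cW$ changes the real metric by a bounded factor,
  we also have $q(u)\le c_1t^{-r}|p(tz)|$ for a constant $c_1$. A given
  $v$ belongs to $\cW u$ for at most one $u$ in each coset of $\Gamma$.
  Integration over $v$ therefore gives
  \begin{equation}\label{eqn:upper}
    \delta_{r,t}(K)\le\frac{t^n}{\vol(\cW)}\int_{K'}
    \frac{\kappa\bigl(c_1t^{-r}|p(tz)|\bigr)}{|\Delta(tz)|}\,dz .
  \end{equation}

  Suppose that $K'$ lies in a fixed ball. If $r=\alpha$, then by
  (\ref{eqn:leading}) and Lemma~\ref{lem:denom}(c) the numerator in
  (\ref{eqn:upper}) is bounded, and it vanishes unless $|p_0(z)|$
  exceeds a positive constant. In the latter case $|\Delta_0(z)|$ is
  bounded below as well, since $p_0$ and $\Delta_0$ have the same zeros.
  If instead $L=-K_X$ and $r>\alpha$, then $p=\Delta$, and
  Lemmas \ref{lem:denom}(c) and \ref{lem:global} give
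  $\kappa(Q)=O(Q\log^{\rho-1}(Q+2))$ for all $Q>0$. In both cases we
  obtain
  \[
    \limsup\mu_t(K)\le c_2\vol(K'),
  \]
  where $c_2$ depends on the ball but not on $K$ or $K'$.

  The set $E=V(\R)\ssm\cO(\R)$ is closed, null, and $N(\R)$-stable. For
  any compact subset $E_0\subset E$, the set $\cW E_0$ is thus compact
  and null. Given $\epsilon>0$, we can therefore take $K$ to be a
  neighborhood of $E_0$ with $\limsup\mu_t(K)<\epsilon$. The interior of
  $K$ then has $\mu'$-measure at most $\epsilon$, so $\mu'$ is locally
  finite on $V(\R)$. For $F\in C_c(V(\R))$, take $E_0=E\cap\supp F$ and
  use a partition of unity to split $F$ into a function in
  $C_c(\cO(\R))$ and one supported in the interior of $K$. This shows
  that $\limsup|\mu_t(F)-\mu'(F)|\le2\epsilon\sup|F|$.
\end{proof}

\subsection{The critical zoom}

Let $w\in(N/J)(\Q)$, and notice that $w$ contains rational points since
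$J$ is unipotent. For any such point $u$ we have
\[
  \Gamma u\cap w=u\Lambda_u,\qquad\text{where}\quad
  \Lambda_u=u^{-1}\Gamma u\cap J(\Q)
\]
is an arithmetic lattice in $J(\R)$. The density in Theorem~1 is thus
the finite sum
\[
  \theta_w(Q)=\sum_u\frac1{\vol(J(\R)/\Lambda_u)},
\]
with one point $u\in w$ taken from each coset of $\Gamma$ in $S(Q)$ that
meets $w$.

\begin{proof}[Proof of Theorem~1]
  If $z_t(u)$ lies in a fixed compact set, then (\ref{eqn:height}),
  (\ref{eqn:leading}), and Lemma~\ref{lem:denom}(c) bound $H(u)$ from
  below by a positive multiple of $t^{-\alpha}$. This proves the claim
  for $r<\alpha$.

  Let $r=\alpha$. By Lemma~\ref{lem:tail} it suffices to consider a
  non-negative $F\in C_c(\cO(\R))$. For small $t$, all points
  contributing to $\delta_{\alpha,t}(F)$ lie in $S(Q)$ for a fixed $Q$.
  By Proposition~\ref{prop:fibration}, their images under $\pi$ lie in a
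  fixed compact set. Since $N/J$ is affine, Lemma~\ref{lem:denom}(b)
  shows that $\pi(S(Q))$ is closed and discrete. The contributing points
  therefore belong to finitely many disjoint sets $u\Lambda_u$, which do
  not depend on $t$. We include among them all such sets that contribute
  to $\mu(F)$; these are finite in number for the same reasons.

  The denominator is constant on $u\Lambda_u$, so a point $v$ of this
  set satisfies $H(v)\le t^{-\alpha}$ exactly when
  $q(u)\le t^{-\alpha}\|p(v)\|_\infty$. By (\ref{eqn:leading}) the right
  hand side is $|p_0(z_t(v))|+o(1)$. Since $p_0$ is homogeneous of
  positive degree and $\cO_{uJ}$ is a cone, the level set
  $\{|p_0|=q(u)\}$ is $\nu_{uJ}$-null. Corollary~\ref{cor:coset}
  therefore shows that the contribution of $u\Lambda_u$ to $\mu_t(F)$
  tends to
  \[
    \frac1{\vol(J(\R)/\Lambda_u)}\int_{|p_0|\ge q(u)}F\,d\nu_{uJ}.
  \]
  These limits add up to $\mu(F)$. Finally, $\mu\ne0$ because $|p_0|$ is
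  unbounded on each cone $\cO_w$.
\end{proof}

For a dense open subset $U\subset X$, let $\alpha(x,U)$ be the infimum
of the numbers $a$ for which $\dist(x,y_i)^aH(y_i)$ is bounded along
some sequence $y_i\to x$ in $U(\Q)\ssm\{x\}$. The \emph{essential
approximation constant} of $x$ is the supremum of $\alpha(x,U)$ over all
$U$. The following result shows that the critical value cannot be
changed by shrinking $\Omega$.

\begin{cor}
  We have $\alpha(x,U)=\alpha$ for every dense open subset
  $U\subset\Omega$. The essential approximation constant of $x$ is
  therefore the least $L$-degree of a very free rational curve in
  $X_\C$.
\end{cor}
\begin{proof}
  The first paragraph of the previous proof gives $\alpha(x,U)\ge\alpha$.
  For the opposite inequality, choose $u\in U(\Q)$ and set $w=uJ$. The
  tangent cone at $x$ to the closure of $w\ssm U$ has dimension less
  than $\dim J$. We can therefore find $F\in C_c(\cO(\R))$ with support
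  disjoint from this cone and with $\int F\,d\nu_w>0$. For all small
  $t$, Corollary~\ref{cor:coset} provides a point $v\in u\Lambda_u$ with
  $z_t(v)\in\supp F$. This point lies in $U$ when $t$ is small, and it
  satisfies $\dist(x,v)=O(t)$ and $H(v)=O(t^{-\alpha})$. The last claim
  follows from Lemma~\ref{lem:order}.
\end{proof}

\subsection{Weaker zooms}

\begin{proof}[Proof of Theorem~2]
  We have $p_0=\Delta_0$ and $m=\alpha-n$. Let $F\in C_c(\cO(\R))$ be
  non-negative, and fix $a>0$. Since $at^{\alpha-r}\to\infty$,
  Lemma~\ref{lem:global} shows that the sets $S_t=S(at^{\alpha-r})$
  satisfy (\ref{eqn:hyp}) with $N_1=N$ and $\Lambda=\Gamma$. Combining
  Proposition~\ref{prop:count} with the estimate for $\kappa$, we obtain
  \[
    \frac{t^{r-n}}{|\log t|^{\rho-1}}\sum_{q(u)\le at^{\alpha-r}}F(z_t(u))
    \ \longrightarrow\
    c_0\,(r-\alpha)^{\rho-1}\int\frac a{|p_0(z)|}\,F(z)\,dz .
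  \]
  On the other hand, the condition $H(u)\le t^{-r}$ says that
  $q(u)\le(|p_0(z_t(u))|+o(1))\,t^{\alpha-r}$. Given $\epsilon>0$, write
  $F$ as a finite sum of non-negative functions, each supported in a set
  of the form $\{a<|p_0|<(1+\epsilon)a\}$. Applying the above limit with
  $a$ and with $(1+\epsilon)a$ bounds each term from below and above. As
  $\epsilon\to0$ we deduce that
  $\mu_t(F)\to(r-\alpha)^{\rho-1}\omega_x(F)$. By Lemma~\ref{lem:tail}
  this holds for all $F\in C_c(V(\R))$, and the theorem follows since
  $\log Y=r|\log t|$.
\end{proof}

\section{Examples}\label{sec:examples}

By Theorem~1, the measure $\mu$ is singular unless $J=N$, in which case
it has density $\theta_N(|p_0|)/|\Delta_0|$ when $dj=du$. The cascade
decides between these alternatives. Let $\Sigma$ be the set of simple
roots that do not belong to the Levi subgroup of $P$.

\begin{prop}\label{prop:criterion}
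  If $\Sigma$ is contained in the cascade, then $\mu$ is absolutely
  continuous. The converse is true when $G$ is quasi-split.
\end{prop}
\begin{proof}
  The simple roots in $\fr n$ form the set $-w_0\Sigma$, and $-w_0$
  fixes each root of the cascade. Since $\fr j$ is $T$-stable, it
  contains every $e_i$. If $\Sigma$ lies in the cascade, then the
  subalgebra $\fr j+\fr m$ contains all simple root vectors, so $J=N$.
  If $G$ is quasi-split, then $M\subset B_0$, and the only simple roots
  that can occur in $\fr j$ are among the $\beta_i$. This proves the
  converse.
\end{proof}

\begin{example}
  Let $X=\Gr(k,d)$ with $2k\le d$, equipped with the standard Pl\"ucker
  height. The roots $\beta_i$ are $\varepsilon_i-\varepsilon_{d+1-i}$
  for $1\le i\le k$, so $\alpha=k$ and $m=k^2$. We have $J=\Hom(y_0,x)$.
  The measure $\mu$ is carried by subspaces $\Hom(x,W/x)\subset V$,
  where $W\supset x$ is a rational subspace of dimension $2k$. If
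  $d=2k$, then $V$ is the space of $k\times k$ matrices and
  \[
    \mu=\frac{\theta(|\det z|)}{|\det z|^{2k}}\,dz ,
  \]
  where $\theta(Q)$ counts the classes $u\in M_k(\Q)/M_k(\Z)$ whose
  kernel, as a map $\Z^k\to(\Q/\Z)^k$, has index at most $Q$. The case
  $k=1$ is Pagelot's result for projective spaces.
\end{example}

\begin{example}
  Let $X$ be a smooth quadric of dimension $n\ge3$ with a rational
  point, for example the unit sphere, and let $L$ be the hyperplane
  bundle. The roots $\beta_i$ are $\varepsilon_1\pm\varepsilon_2$, so
  $\alpha=2$, $m=n$, and $J=N$. Here $p_0$ is a non-degenerate quadratic
  form, and the density of $\mu$ is a step function of $|p_0|$ divided
  by $|p_0|^n$.
\end{example}

\begin{example}
  If $G$ is split and $P=B$, then $M=T$, and $J$ is the product of the
  root subgroups of the cascade. For complete flags in $\Q^d$ and
  $L=-K_X$, formula (\ref{eqn:alpha}) gives
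  $\alpha=2\lfloor d^2/4\rfloor$ and $m=\dim J=\lfloor d/2\rfloor$. The
  zoom measures thus become uniform in dimension $\binom d2$ for every
  $r>\alpha$, but concentrate on subspaces of dimension
  $\lfloor d/2\rfloor$ when $r=\alpha$.
\end{example}

\begin{example}
  Let $X$ be the variety of isotropic $3$-dimensional subspaces for a
  split quadratic form in $d\ge9$ variables, with its Pl\"ucker height.
  The roots $\beta_i$ are $\varepsilon_1+\varepsilon_2$ and
  $\varepsilon_3\pm\varepsilon_4$. We obtain $\alpha=4$ and $m=d-1$,
  while $n=3d-15$. Since $\Sigma=\{\varepsilon_3-\varepsilon_4\}$,
  Proposition~\ref{prop:criterion} shows that $\mu$ is absolutely
  continuous even though $m<n$. In this case $J=N$ is not abelian.
\end{example}

\end{document}
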